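\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newenvironment{proof}{\begin{trivlist}\item[] \mbox{\it Proof. }}
{\hfill$\Box$ \end{trivlist}}

\newcommand{\pa}{\mathit{pa}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\PC}{\mathsf{C}}
\newcommand{\PF}{\mathsf{F}}
\newcommand{\PK}{\mathsf{K}}
\newcommand{\PQ}{\mathsf{Q}}
\newcommand{\size}{\mathrm{size}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bD}{\boldsymbol{D}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bI}{\boldsymbol{I}}
\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bY}{\boldsymbol{Y}}
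\newcommand{\bZ}{\boldsymbol{Z}}
\newcommand{\bGam}{\boldsymbol{\Gamma}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\boldeta}{\boldsymbol{\eta}}

\begin{document}
\title{On the size of linear and semidefinite approximations of polytopes
for learning Bayes nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Learning Bayesian network structure by linear programming requires a
manageable description, or outer approximation, of the characteristic imset
polytope. We determine how large such a description has to be for $n$
variables with at most $k$ parents each, allowing arbitrary auxiliary
variables and semidefinite constraints. Dynamic programming gives an exact
linear description of size $2^{n}n^{O(k)}$. We show that this is optimal as
$k$ grows: for every $\varepsilon>0$ there is a $k$ for which size
$2^{(1-\varepsilon)n}$ is necessary. For approximation within a factor $\rho$,
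the least size lies between $2^{n/(2\rho)}$ and $2^{n/\rho}n^{O(k)}$, for all
$\rho$ up to the order of $k/\log^{2}k$, while the factor $k+1$ needs only
polynomial size. Finally, the least exact description has size $2^{\Theta(n)}$
already for $k=2$. No complexity hypothesis is used. The main tool is a
construction of square roots for conditional expectations of positive
semidefinite matrices.
\end{abstract}

\section{Introduction}

The structure of a {\em Bayesian network\/} (BN) is described by an acyclic
directed graph on a set of $n$ variables. It is commonly learned from data by
maximizing a decomposable, score equivalent criterion over the graphs in which
every node has at most $k$ parents. This task is NP-hard for $k\geq 2$
\cite{Chi96}. Dynamic programming over sets of nodes solves it in about
$2^{n}$ steps \cite{KS04,SM06}.

The polyhedral approach replaces graphs by vectors, so that the criterion
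becomes a linear objective on a polytope. Jaakkola et al.\ \cite{Jaa10} used
the indicators of parent sets. Standard and {\em characteristic imsets\/}
\cite{Stu05,HLS12} have the advantage of representing each BN structure only
once. To optimize over one of these polytopes by {\em linear programming\/}
(LP), one needs a description of it by inequalities, or at least a good outer
approximation. Studen\'{y} and Haws \cite{SH11} compared the approximation
from \cite{Jaa10} with the one proposed by Studen\'{y} and Vomlel \cite{SV11}.
They pointed to the description of the polytope as the main open question and
asked for relaxations with fewer inequalities. Many facets have been found
since then \cite{CHS17,CJKB17}, recently also under a bound on the number of
parents \cite{CHP26}.

The number of facets, however, does not tell what the approach can achieve. A
polytope with many facets may be the projection of a polyhedron with few, or
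of the feasible set of a small semidefinite program. Such a representation is
called a {\em lift}, or an extended formulation \cite{Yan91,FMPTW15,GPT13}.
For fixed $k$ the polytope has polynomial dimension. The basic questions are
therefore whether some lift is substantially smaller than the table used by
dynamic programming, and how accurate a lift of a given size can be.

As concerns algorithms, Harviainen, Rychkova and Koivisto \cite{HRK23} showed
that the base $2$ is optimal under the strong exponential time hypothesis.
Their parent sets grow with $n$, and they left the case of constant $k$ open.
Moreover, subexponential algorithms incompatible with that hypothesis have
recently been reported \cite{KKN26}. As concerns lifts, unconditional bounds
are known for other problems. G\"{o}\"{o}s, Jain and Watson \cite{GJW18}
proved the bound $2^{\Omega(n/\log n)}$ for exact linear lifts of stable set
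polytopes. For approximating constraint satisfaction problems, Kothari, Meka
and Raghavendra \cite{KMR17} obtained $2^{n^{c}}$, with a small $c>0$, in the
linear case, and Lee, Raghavendra and Steurer \cite{LRS15} obtained a
quasi-polynomial bound in the semidefinite case. These exponents are all
sublinear, so they do not allow a comparison with dynamic programming.

In this paper, we answer both questions, for linear and semidefinite lifts at
once. First, we show that the base $2$ cannot be lowered uniformly in $k$,
even if a small relative error is permitted (Theorem \ref{thm.two}). Second,
we show that the least size of an approximation within a factor $\rho$ is
$2^{\Theta(n/\rho)}$, with the constant in the exponent between $1/2$ and $1$,
whenever $k\geq C\rho\log^{2}(2\rho)$ (Theorem \ref{thm.trade}). Consequently,
no lift of subexponential size improves the worst-case factor of the
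approximations compared in \cite{SH11} by more than $O(\log^{2}k)$. Third, we
show that exact lifts need size $2^{\Omega(n)}$ already for two parents
(Theorem \ref{thm.k2}). All three results come from one general lower bound
(Proposition \ref{prop.general}), which also gives the exponent
$(1-\varepsilon)n$ for semidefinite approximations of sparse constraint
satisfaction problems (Corollary \ref{cor.csp}).

\section{Notation and terminology}

The set of variables is denoted by $N$, and $n=|N|$. We write
$[m]=\{1,\ldots,m\}$, and $\log$ is the binary logarithm. In asymptotic
statements, $n$ tends to infinity while the parameters called constants are
fixed. We often use the estimate $\sum_{j\leq t}\binom{n}{j}\leq (en/t)^{t}$
for $1\leq t\leq n$.

Let $G$ be an acyclic directed graph over $N$ and $\pa_{G}(v)$ the set of
parents of $v$. The vector $\boldeta_{G}$ has a component for each $v\in N$
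and each {\em non-empty\/} $B\subseteq N\setminus\{v\}$: we put
$\eta_{G}(v|B)=1$ if $B=\pa_{G}(v)$, and $\eta_{G}(v|B)=0$ otherwise. The {\em
characteristic imset\/} $\cc_{G}$ is the zero-one vector indexed by sets
$S\subseteq N$, $|S|\geq 2$, with
\begin{equation}
\cc_{G}(S)=1 ~~\Leftrightarrow~~
S\setminus\{v\}\subseteq\pa_{G}(v) ~\mbox{ for some } v\in S.
\label{eq.char}
\end{equation}
By acyclicity there is at most one such $v$. Hence, as observed in
\cite{SH11}, $\cc_{G}$ is the image of $\boldeta_{G}$ by the linear mapping
\begin{equation}
\cc(S)=\sum_{v\in S}\ \sum_{B\supseteq S\setminus\{v\}}\eta(v|B).
\label{eq.eta-to-c}
\end{equation}
Let $\PF_{n,k}$ and $\PC_{n,k}$ be the convex hulls of the vectors
$\boldeta_{G}$ and $\cc_{G}$, respectively, where $G$ runs over the acyclic
directed graphs in which each node has at most $k$ parents. Both polytopes
contain the origin, which encodes the empty graph.

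Given $\rho\geq 1$, a {\em $\rho$-approximation\/} of $\PC_{n,k}$ is a convex
set $\PQ$ such that
$$
\PC_{n,k}\subseteq\PQ\subseteq\rho\cdot\PC_{n,k}\,,
$$
and analogously for $\PF_{n,k}$. The second inclusion says that, for every
linear objective, maximizing over $\PQ$ overestimates the best possible gain
over the empty graph at most $\rho$ times.

Matrices are real and denoted by bold capitals; $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$ are the Frobenius norm and scalar product. For
symmetric matrices, $\bA\preceq\bB$ means that $\bB-\bA$ is {\em positive
semidefinite\/} (PSD). We use the L\"{o}wner--Heinz inequality: if
$0\preceq\bA\preceq\bB$ and $0<t\leq 1$, then $\bA^{t}\preceq\bB^{t}$ (see
Chapter V of \cite{Bha97}).

A {\em lift of size $r$} of a convex set $\PQ$ is a representation
\begin{equation}
\PQ=\{z;\ \exists\,y \mbox{ with } (z,y)\in{\cal L} \mbox{ and }
\bM(z,y)\succeq 0\},
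\label{eq.lift}
\end{equation}
where ${\cal L}$ is an affine subspace and $\bM$ an affine mapping into
symmetric matrices of order $r$. The lift is {\em linear\/} if these matrices
are diagonal, which means that it consists of $r$ linear inequalities and any
number of equations. Passing to a linear image of $\PQ$, or to its
intersection with an affine subspace, does not increase the size.

The least size of a lift of a $\rho$-approximation of $\PC_{n,k}$ is denoted
by $\size(n,k,\rho)$. By (\ref{eq.eta-to-c}), every lower bound on this number
applies to approximations of $\PF_{n,k}$ as well. Our upper bounds are proved
for $\PF_{n,k}$ and use linear lifts only.

\section{Two ways of approximating the polytope}

The two constructions in this section adapt known algorithms. They are the
benchmarks for the lower bounds.

\subsection{Elementary constraints}

The first is a polyhedral form of the usual random ordering argument; see
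\cite{Zie08} for related approximation algorithms.

\begin{lemma}\label{lem.elem}
The constraints $\eta(v|B)\geq 0$ and $\sum_{B}\eta(v|B)\leq 1$ for $v\in N$,
together with $\eta(v|B)=0$ for $|B|>k$, define a $(k+1)$-approximation of
$\PF_{n,k}$. In particular, $\size(n,k,k+1)\leq n^{k+1}$.
\end{lemma}

\begin{proof}
A vertex $\boldeta$ of this product of simplices encodes a directed graph,
possibly with cycles. Order $N$ at random. If a node comes after all its $j$
parents, let it keep them with probability $(j+1)/(k+1)$; in all other cases
remove all its parents. The resulting graph is acyclic and the expectation of
its code is $\boldeta/(k+1)$.
\end{proof}

Both approximations compared in \cite{SH11} are shown there to lie within the
image of the elementary constraints. Restricted by $\cc(S)=0$ for $|S|>k+1$,
they are therefore $(k+1)$-approximations of $\PC_{n,k}$.

\begin{example}\rm
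Let $N=\{a,b,c\}$, with components ordered as $ab,ac,bc,abc$. The image of the
polyhedron from \cite{Jaa10} has just one vertex outside $\PC_{3,2}$, namely
$[1,1,1,\frac{3}{2}]$; see \cite{SH11}. It is $\frac{3}{2}$ times the average
of the imsets $[1,1,0,1]$, $[1,0,1,1]$ and $[0,1,1,1]$. As $\cc(abc)\leq 1$ on
$\PC_{3,2}$, the factor of this approximation is exactly $\frac{3}{2}$.
\end{example}

\subsection{Dynamic programming}

Dynamic programming for BN structure is a shortest path computation
\cite{YM13}, and such computations give lifts by flows \cite{MRC90}. Accuracy
can be traded for size by ordering only a part of the nodes, in the spirit of
the algorithms of Kundu, Parviainen and Saurabh \cite{KPS24}.

\begin{lemma}\label{lem.dp}
For every $\rho\geq 1$, some $\rho$-approximation of $\PF_{n,k}$ has a linear
lift of size at most $n^{k+2}\,2^{\lceil n/\rho\rceil}$.
\end{lemma}

\begin{proof}
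Given $Y\subseteq N$, let $\PF^{Y}$ be the face of $\PF_{n,k}$ on which the
nodes outside $Y$ have no parents. Consider the network on the subsets of $Y$
with an arc labelled $(v|B)$ from $S$ to $S\cup\{v\}$ whenever
$v\in Y\setminus S$, $B\subseteq S\cup(N\setminus Y)$ and $|B|\leq k$. The
labels on paths from $\emptyset$ to $Y$ describe exactly the vertices of
$\PF^{Y}$. Unit flows are convex combinations of paths, so $\PF^{Y}$ has a
linear lift with one inequality per arc, at most $n^{k+1}2^{|Y|}$ in total.

Put $t=\lceil n/\rho\rceil$ and let $Y_{1},\ldots,Y_{n}$ be the intervals of
length $t$ in a cyclic order on $N$. Let $\boldeta^{j}$ arise from $\boldeta$
by setting to zero the components with $v\notin Y_{j}$. The set of $\boldeta$
with $\boldeta^{j}\in\PF^{Y_{j}}$ for all $j$ contains $\PF_{n,k}$. Each of
its points satisfies
$\boldeta=\frac{1}{t}\sum_{j}\boldeta^{j}\in\frac{n}{t}\,\PF_{n,k}
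\subseteq\rho\,\PF_{n,k}$.
\end{proof}

\section{A lower bound on the size of lifts}

This section does not involve graphs. Its general plan is that of
\cite{LRS15}: turn a small lift into an approximate sum of squares of low
degree, and then apply a functional which is non-negative on such squares. Our
functional truncates a planted distribution, as in the pseudo-calibration
method of \cite{BHKKMP19}, which was applied to linear lifts in \cite{BR20}.
The step that gives sharp exponents is Lemma \ref{lem.root}.

\subsection{Factorization}

We recall the standard link between lifts and factorizations
\cite{Yan91,FMPTW15,GPT13}.

\begin{lemma}\label{lem.factor}
Let $\PQ\neq\emptyset$ have a lift of size $r$. Then there are PSD matrices of
order $r+1$, one $\bB_{z}$ for each $z\in\PQ$ and one $\bA_{f}$ for each
affine function $f$ non-negative on $\PQ$, such that
$f(z)=\tr(\bA_{f}\bB_{z})$.
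\end{lemma}

\begin{proof}
Replace ${\cal L}$ in (\ref{eq.lift}) by the affine hull of the feasible
pairs. The kernel of $\bM$ at a relative interior point of the feasible set is
contained in the kernel at every feasible point, and so at every point of
${\cal L}$. After restriction to the orthogonal complement of this kernel, the
program is strictly feasible. Semidefinite duality then gives $\bA\succeq 0$
and $a\geq 0$ with $f(z)=\tr(\bA\,\bM(z,y))+a$ on ${\cal L}$. Fix a feasible
$y$ for each $z\in\PQ$, and append the diagonal entries $a$ to $\bA$ and $1$
to $\bM(z,y)$.
\end{proof}

\subsection{Square roots of conditional expectations}

Fix $0<\theta<1$ and $1<p\leq 2$, and put
$$
\kappa=\theta\,(p-1)/4\,.
$$
We prove an inequality for one random bit and then iterate it. This is the
pattern of the proof of matrix hypercontractivity in \cite{BRW08}, but here
each step is non-linear and doubles the order of the matrices.

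\begin{lemma}\label{lem.bit}
Let $\bG_{0},\bG_{1}$ be PSD, $\bG=(1-\theta)\bG_{0}+\theta\bG_{1}$ and
$\bD=\bG_{1}^{1/2}-\bG^{1/2}$. Then
$$
\tr\,(\bG+\kappa\bD^{2})^{p}\leq
(1-\theta)\tr\bG_{0}^{p}+\theta\tr\bG_{1}^{p}\,.
$$
\end{lemma}

\begin{proof}
For $t>0$ we have $t^{p-1}\geq 1+(p-1)\ln t$ and $\ln t\geq 2-2/\sqrt{t}$.
Hence
$$
t^{p}-1-p(t-1)\geq (p-1)(t\ln t-t+1)\geq (p-1)(\sqrt{t}-1)^{2}.
$$
By homogeneity and continuity, for all $\lambda,\mu\geq 0$,
\begin{equation}
\mu^{p}-\lambda^{p}-p\lambda^{p-1}(\mu-\lambda)\geq
(p-1)\,\lambda^{p-1}(\sqrt{\mu}-\sqrt{\lambda})^{2}.
\label{eq.scalar}
\end{equation}
Let $\bA,\bB$ be PSD, with orthonormal eigenvectors $a_{i},b_{j}$ and
eigenvalues $\lambda_{i},\mu_{j}$. Sum (\ref{eq.scalar}) over the pairs
$(\lambda_{i},\mu_{j})$ with the weights $(a_{i}^{\top}b_{j})^{2}$. Since
$b_{j}^{\top}(\bB^{1/2}-\bA^{1/2})a_{i}=
(\sqrt{\mu_{j}}-\sqrt{\lambda_{i}})\,b_{j}^{\top}a_{i}$, the result is
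\begin{equation}
\begin{split}
\tr\bB^{p}-\tr\bA^{p}&-p\tr\big(\bA^{p-1}(\bB-\bA)\big)\\
&\geq (p-1)\tr\big(\bA^{p-1}(\bB^{1/2}-\bA^{1/2})^{2}\big)\geq 0\,.
\end{split}
\label{eq.klein}
\end{equation}
Take $\bA=\bG$ and average over $\bB=\bG_{0},\bG_{1}$ with the weights
$1-\theta,\theta$. The linear terms cancel, and we get
\begin{equation}
(1-\theta)\tr\bG_{0}^{p}+\theta\tr\bG_{1}^{p}-\tr\bG^{p}
\geq 4\kappa\tr(\bG^{p-1}\bD^{2}).
\label{eq.gain}
\end{equation}

Now put $\bH=\bG+\kappa\bD^{2}$. We have
$\bD^{2}\preceq 2\bG_{1}+2\bG\preceq(4/\theta)\bG$. Thus $\bH\preceq 2\bG$,
and $\bH^{p-1}\preceq 2\bG^{p-1}$ by the L\"{o}wner--Heinz inequality. Using
(\ref{eq.klein}) with $\bA=\bH$ and $\bB=\bG$,
$$
\tr\bH^{p}-\tr\bG^{p}\leq p\,\kappa\tr(\bH^{p-1}\bD^{2})
\leq 4\kappa\tr(\bG^{p-1}\bD^{2}).
$$
It remains to compare this with (\ref{eq.gain}).
\end{proof}

A {\em $\theta$-random subset\/} of a finite set contains each element
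independently with probability $\theta$.

\begin{lemma}\label{lem.root}
Let $\bA$ assign a PSD matrix of order $r$ to each subset of a finite set
$\Omega$, and let $U$ be a $\theta$-random subset of $\Omega$. There are
matrices $\bZ_{S}$, $S\subseteq\Omega$, of a common shape with $r$ rows, such
that
\begin{gather}
\E\,\bA(U\cup W)=\Big(\sum_{S\subseteq W}\bZ_{S}\Big)
\Big(\sum_{S\subseteq W}\bZ_{S}\Big)^{\top}
\quad\mbox{for all } W\subseteq\Omega,
\label{eq.root}\\
\sum_{S\subseteq\Omega}\big(\kappa^{|S|}\,\|\bZ_{S}\|^{2}\big)^{p}
\leq r^{p-1}\,\E\tr\bA(U)^{p}.
\label{eq.decay}
\end{gather}
\end{lemma}

\begin{proof}
We first find a PSD matrix $\bGam$, with blocks $\bGam_{S,S'}$ of order $r$
indexed by $S,S'\subseteq\Omega$, such that
$\tr\bGam^{p}\leq\E\tr\bA(U)^{p}$ and
\begin{equation}
\sum_{S,S'\subseteq W}\kappa^{-(|S|+|S'|)/2}\,\bGam_{S,S'}=\E\,\bA(U\cup W)
\quad\mbox{for all } W\subseteq\Omega.
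\label{eq.blocks}
\end{equation}
We use induction on $|\Omega|$, for all $r$ at once. For $\Omega=\emptyset$
take $\bGam=\bA(\emptyset)$.

Otherwise, choose $\omega\in\Omega$ and put
$\Omega'=\Omega\setminus\{\omega\}$. For each $U'\subseteq\Omega'$ apply Lemma
\ref{lem.bit} to $\bG_{0}=\bA(U')$ and $\bG_{1}=\bA(U'\cup\{\omega\})$, and
define a PSD matrix of order $2r$:
$$
\bA'(U')=\begin{pmatrix}\bG^{1/2}\\ \sqrt{\kappa}\,\bD\end{pmatrix}
\begin{pmatrix}\bG^{1/2}\\ \sqrt{\kappa}\,\bD\end{pmatrix}^{\top}.
$$
Its non-zero eigenvalues are those of $\bG+\kappa\bD^{2}$. Therefore
$\E\tr\bA'(U')^{p}\leq\E\tr\bA(U)^{p}$ for a $\theta$-random $U'$. Moreover,
\begin{equation}
(\bI,\,0)\,\bA'(U')\,(\bI,\,0)^{\top}=\bG,\qquad
(\bI,\,\kappa^{-1/2}\bI)\,\bA'(U')\,(\bI,\,\kappa^{-1/2}\bI)^{\top}=\bG_{1}.
\label{eq.recover}
\end{equation}
Let $\bGam$ be the matrix given by the induction hypothesis for $\bA'$. Split
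its $2r$ rows and columns labelled by $S\subseteq\Omega'$ into two halves,
labelled by $S$ and $S\cup\{\omega\}$. Take the identity (\ref{eq.blocks}) for
$\bA'$ and $W\subseteq\Omega'$, and apply to it the two linear operations in
(\ref{eq.recover}). This gives (\ref{eq.blocks}) for $\bA$ and the sets $W$
and $W\cup\{\omega\}$, respectively. The induction is complete.

Write $\bGam=\bY\bY^{\top}$ and let $\bZ_{S}$ be $\kappa^{-|S|/2}$ times the
rows of $\bY$ labelled by $S$. Then (\ref{eq.blocks}) becomes (\ref{eq.root}).
The number $\kappa^{|S|}\|\bZ_{S}\|^{2}$ is the sum of the $r$ diagonal
entries of $\bGam_{S,S}$. By convexity, the left side of (\ref{eq.decay}) is
at most $r^{p-1}$ times the sum of the $p$-th powers of all diagonal entries
of $\bGam$. By Jensen's inequality, this sum is at most $\tr\bGam^{p}$.
\end{proof}

\subsection{Random objectives}\label{ssec.objectives}

Let $\Omega$ be a disjoint union of finite sets $\Omega_{v}$, $v\in N$, whose
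elements are called {\em cells}. Later, a cell will stand for a node together
with a parent set. Let $X$ be a finite set with the uniform distribution.
Assume that each $x\in X$ selects cells $\pi_{v}(x)\in\Omega_{v}$ for all
$v\in N$, and a set $V_{x}\subseteq N$ of {\em active\/} nodes. Put
$$
\pi_{T}(x)=\{\pi_{v}(x);\ v\in T\}\quad\mbox{for } T\subseteq N,
$$
and let $z_{x}\in\{0,1\}^{\Omega}$ be the indicator of $\pi_{V_{x}}(x)$. A set
$U\subseteq\Omega$ defines the objective
$z(U)=\sum_{\omega\in U}z(\omega)$. Its supremum over a set
$\PQ\subseteq\mathbb{R}^{\Omega}$ is denoted by $\PQ(U)$.

Roughly, the next proposition says that if a few cells nearly determine $x$,
then a small lift cannot certify that a random objective has a small value.

\begin{proposition}\label{prop.general}
Let $0<\varepsilon\leq 1$, let $d$ be an integer with $1\leq d\leq n/2$, and
put $K=(en/d)^{2d}$. Let $\PQ$ contain all the vectors $z_{x}$ and have a lift
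of size $r$. Let $U$ be a $\theta$-random subset of $\Omega$. Assume that, for
some numbers $s$ and $\beta$,
\begin{itemize}
\item[(a)] $\E_{x}|V_{x}|\geq s+1$,
\item[(b)] $\Prob_{U}[\,\PQ(U\cup W)>s\,]\leq 1/(2Kn)$ whenever
$W\subseteq\Omega$, $|W|\leq 2d$,
\item[(c)] $\Prob_{x}[\,\pi_{T}(x)=S\,]\leq\beta$ whenever $T\subseteq N$,
$|T|>d$ and $S\subseteq\Omega$.
\end{itemize}
Then
$$
(r+1)^{1+2\varepsilon}\ \geq\ \frac{1}{\beta}\cdot
\left(\frac{(\varepsilon\theta/4)^{d}}{4K^{2}n}\right)^{4}.
$$
\end{proposition}

\begin{proof}
Put $p=1+\varepsilon$, $\kappa=\varepsilon\theta/4$ and $R=r+1$. By (a) and
(b), $0\leq s\leq n$. Lemma \ref{lem.factor} gives PSD matrices of order $R$
with
$$
\tr\big(\bA(U)\bB(x)\big)=s-z_{x}(U)\qquad\mbox{whenever } \PQ(U)\leq s.
$$
For the other sets $U$ put $\bA(U)=0$. Then all these traces lie in $[0,n]$.
Let $\bar{\bB}=\E_{x}\bB(x)$. Replace $\bA(U)$ by
$\bar{\bB}^{1/2}\bA(U)\bar{\bB}^{1/2}$ and $\bB(x)$ by
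$\bar{\bB}^{-1/2}\bB(x)\bar{\bB}^{-1/2}$, inverting on the range of
$\bar{\bB}$. This range contains the range of each $\bB(x)$, so the traces of
the products are unchanged, and now
\begin{equation}
\tr\bA(U)\leq n,\qquad \E_{x}\tr\bB(x)\leq R.
\label{eq.normal}
\end{equation}
Take the matrices $\bZ_{S}$ from Lemma \ref{lem.root} and put
$\bPhi_{x}(T)=\bB(x)^{1/2}\bZ_{\pi_{T}(x)}$ for $T\subseteq N$. By
(\ref{eq.root}),
\begin{equation}
h_{x}(T)\equiv\E_{U}\tr\big(\bA(U\cup\pi_{T}(x))\,\bB(x)\big)
=\Big\|\sum_{T'\subseteq T}\bPhi_{x}(T')\Big\|^{2}.
\label{eq.square}
\end{equation}

We need two estimates of these coefficients. Since $h_{x}\leq n$, M\"{o}bius
inversion of the sums in (\ref{eq.square}) gives
\begin{equation}
\|\bPhi_{x}(T)\|\leq 2^{|T|}\sqrt{n}\qquad\mbox{for all } x \mbox{ and } T.
\label{eq.low}
\end{equation}
Next, let $d<|T|\leq 2d$ and write $P_{S}=\Prob_{x}[\pi_{T}(x)=S]$. By (c),
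$\sum_{S}P_{S}^{\,p/(p-1)}\leq\beta^{1/(p-1)}$. By (\ref{eq.normal}), the
right side of (\ref{eq.decay}) is at most $R^{p-1}n^{p}$. H\"{o}lder's
inequality thus yields
$$
\E_{x}\|\bZ_{\pi_{T}(x)}\|^{2}=\sum_{|S|=|T|}P_{S}\,\|\bZ_{S}\|^{2}
\leq\kappa^{-2d}\,\beta^{1/p}\,R^{1-1/p}\,n\,.
$$
As $\|\bPhi_{x}(T)\|^{2}\leq\tr\bB(x)\cdot\|\bZ_{\pi_{T}(x)}\|^{2}$, the
Cauchy--Schwarz inequality gives
\begin{equation}
\E_{x}\|\bPhi_{x}(T)\|\leq
\kappa^{-d}\sqrt{n}\,\big(\beta R^{2p-1}\big)^{1/(2p)}
\qquad\mbox{for } d<|T|\leq 2d.
\label{eq.high}
\end{equation}

Now we extrapolate set functions from small sets to $N$. For a real function
$f$ on the subsets of $N$ put
$$
{\cal E}(f)=\sum_{|T|\leq 2d}\ \sum_{T'\subseteq T}
(-1)^{|T\setminus T'|}f(T').
$$
If $f$ is the indicator of the supersets of $T_{0}$, then ${\cal E}(f)$ is $1$
for $|T_{0}|\leq 2d$ and $0$ otherwise. Also,
$\sum_{|T|\leq 2d}2^{|T|}\leq K$, so that
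$|{\cal E}(f)|\leq K\max_{|T|\leq 2d}|f(T)|$. We estimate ${\cal E}(h_{x})$ in
two ways.

First, compare $h_{x}$ with
$$
g_{x}(T)\equiv\E_{U}\big[\,s-z_{x}(U\cup\pi_{T}(x))\,\big]
=s-\theta|V_{x}|-(1-\theta)|T\cap V_{x}|\,.
$$
We have ${\cal E}(g_{x})=s-|V_{x}|$. By (b), $|h_{x}(T)-g_{x}(T)|\leq 1/(2K)$
for $|T|\leq 2d$. Together with (a), this shows
\begin{equation}
\E_{x}\,{\cal E}(h_{x})\leq -1/2\,.
\label{eq.negative}
\end{equation}
Second, expanding the square in (\ref{eq.square}) gives
$$
{\cal E}(h_{x})=\sum_{|T_{1}\cup T_{2}|\leq 2d}
\langle\bPhi_{x}(T_{1}),\bPhi_{x}(T_{2})\rangle\,.
$$
All pairs with $|T_{1}|,|T_{2}|\leq d$ occur here, and they contribute
$\|\sum_{|T|\leq d}\bPhi_{x}(T)\|^{2}\geq 0$. By (\ref{eq.low}), the other
pairs contribute at least
$-2K\sqrt{n}\sum_{d<|T|\leq 2d}\|\bPhi_{x}(T)\|$. This sum has at most $K$
terms. Averaging over $x$ and using (\ref{eq.high}) and (\ref{eq.negative}),
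we obtain
$$
1/2\leq 2K^{2}n\,\kappa^{-d}\big(\beta R^{2p-1}\big)^{1/(2p)}.
$$
The claim follows because $2p\leq 4$ and $\kappa^{d}/(4K^{2}n)<1$.
\end{proof}

\subsection{Random scopes}\label{ssec.scopes}

We apply the proposition to $X=[q]^{m}$. Each node $v$ receives a {\em
scope\/} $(i_{v,1},\ldots,i_{v,w})\in[m]^{w}$, all $nw$ entries being
independent and uniform. Put
$$
\Omega_{v}=\{v\}\times[q]^{w},\qquad
\pi_{v}(x)=\big(v,(x_{i_{v,1}},\ldots,x_{i_{v,w}})\big).
$$
Given $0<\varepsilon<1/5$, we fix from now on
$$
\tau=\varepsilon^{2}/24,\qquad \theta=q^{-3\tau w}.
$$

\begin{corollary}\label{cor.scopes}
There is $C_{1}=C_{1}(\varepsilon)$ with the following property. Let
$q,\Delta\geq 2$ and $w\geq C_{1}\log\Delta$ be constants, and let
$m\leq n\leq\Delta m$. With probability $1-o(1)$, the scopes are such that,
for any sets $V_{x}$, any $\PQ$ containing the vectors $z_{x}$ and any $s$
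satisfying (a) and
\begin{itemize}
\item[(b$'$)] $\Prob_{U}[\,\PQ(U\cup W)>s\,]\leq 2^{-m}$ whenever
$|W|\leq 5m/(\varepsilon w)$,
\end{itemize}
every lift of $\PQ$ has size at least $q^{(1-5\varepsilon)m}$.
\end{corollary}

\begin{proof}
Put $d=\lceil 2m/(\varepsilon w)\rceil$. Then $en/d\leq e\Delta w$, and
$2d\leq 5m/(\varepsilon w)$ for large $n$. Choose $C_{1}$ so large that
$w\geq C_{1}\log\Delta$ implies
\begin{equation}
4\log(4/\varepsilon)+16\log(e\Delta w)\leq\varepsilon^{2}w/3\,.
\label{eq.w}
\end{equation}
In particular, $d\leq n/2$ and $\ln(en/d)\leq\varepsilon w/2$. The probability
that the scopes of some $d$ nodes cover at most $(1-\varepsilon)m$ indices is
at most
$$
(en/d)^{d}\,2^{m}e^{-\varepsilon wd}\leq 2^{m}e^{-\varepsilon wd/2}
\leq(2/e)^{m}=o(1).
$$
Outside this event, (c) holds with $\beta=q^{-(1-\varepsilon)m}$.

By (\ref{eq.w}), $4d\log(4/\varepsilon)+8\log K\leq\varepsilon m$. Hence
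(b$'$) implies (b) for large $n$. Further,
$4d\log(1/\theta)=\varepsilon m\log q+O(1)$. Proposition \ref{prop.general}
gives
$$
(1+2\varepsilon)\log(r+1)\geq(1-3\varepsilon)\,m\log q-O(\log n),
$$
which suffices since $(1+2\varepsilon)(1-5\varepsilon)<1-3\varepsilon$.
\end{proof}

The simplest case is $q=2$, $m=n$ and $V_{x}=N$. The convex hull $\PK$ of the
vectors $z_{x}$ is then the {\em marginal polytope\/} of the scopes, of
dimension $O(n)$. A set $U$ describes $n$ constraints of arity at most $w$ on
$n$ binary variables, and $\PK(U)$ is the largest number of them that can be
satisfied simultaneously.

\begin{corollary}\label{cor.csp}
For every $0<\varepsilon<1/5$ there is $w$ such that, for large $n$ and
suitable scopes, the following holds. If $\PQ\supseteq\PK$ and
$\PQ(U)\leq\PK(U)/\varepsilon$ for all $U\subseteq\Omega$, then every lift of
$\PQ$ has size at least $2^{(1-5\varepsilon)n}$.
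\end{corollary}

\begin{proof}
A union bound over $x$ and over sets of nodes shows that
$\PK(U)\geq\varepsilon n/4$ has probability at most
$4^{n}\theta^{\varepsilon n/4}$. For large $w$ this is at most $2^{-n}$, and
$5n/(\varepsilon w)\leq\varepsilon n/4$. Since
$\PK(U\cup W)\leq\PK(U)+|W|$, Corollary \ref{cor.scopes} applies with $s=n/2$.
\end{proof}

\section{Translation to acyclic directed graphs}

To keep the exponent, we cannot afford separate nodes for variables and for
constraints. Each node will play both roles. An element $x\in[q]^{m}$ is
stored in a set of nodes without parents, and each remaining node reads its
scope from that set by choosing its parents there.

\subsection{Codes}

Fix integers $\ell,q\geq 2$ and constants $\alpha,\delta,\zeta\in(0,1)$.
Consider a system of $\ell$-element sets $E(i,a)\subseteq N$, where $i\in[m]$,
$a\in[q]$ and $n/(3\ell)\leq m\leq\delta n$. For $x\in[q]^{m}$ and
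$\Lambda\subseteq N$ put
$$
E(x)=\bigcup_{i\in[m]}E(i,x_{i}),\qquad
L_{i}(\Lambda)=\{a\in[q];\ E(i,a)\cap\Lambda=\emptyset\}.
$$
A {\em code\/} is a sequence of such systems, one for each large $n$, with the
following properties.
\begin{itemize}
\item[(C1)] For each $i$, the $q$ sets $E(i,a)$ are distinct. Each node
belongs to $E(i,a)$ for at most $\log n$ pairs $(i,a)$.
\item[(C2)] For every $\Lambda$ of cardinality $\lceil\delta n\rceil$, either
at least $\zeta m$ of the lists $L_{i}(\Lambda)$ are empty, or
$\sum_{i}\log\max\{1,|L_{i}(\Lambda)|\}\leq\tau m\log q$.
\item[(C3)] $\E_{x}|N\setminus E(x)|\geq\alpha n-o(n)$.
\end{itemize}
The set $\Lambda$ will consist of the last nodes in an ordering consistent
with a graph. Condition (C2) says that the other nodes, which have no parents
in $\Lambda$, are left with few choices.

\subsection{From codes to characteristic imsets}

\begin{proposition}\label{prop.code}
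There is $C_{2}=C_{2}(\varepsilon,\zeta)$ such that, if a code with the above
parameters exists, $k\geq C_{2}\,\ell\log\ell$ and
$1\leq\rho<\alpha/((1+4\zeta)\delta)$, then
$$
\size(n,k,\rho)\geq q^{(1-5\varepsilon)m}\qquad\mbox{for all large } n.
$$
\end{proposition}

\begin{proof}
Put $\gamma=\min\{2\tau^{2},\zeta\}$ and let $w$ be the least integer with
$$
w\geq C_{1}\log(3\ell),\qquad w\geq 5/(\varepsilon\zeta),\qquad
\gamma\zeta w\geq 2\ln(3e\ell/\zeta)+2.
$$
Then $w\ell\leq k$ for a suitable $C_{2}$. We use the following estimate
twice. Suppose that for each $\Lambda$ of cardinality $\lceil\delta n\rceil$
we have $n$ independent events, each of probability at most $e^{-\gamma w}$.
Since $\delta\geq 1/(3\ell)$, the probability that for some $\Lambda$ at least
$\zeta\delta n$ of them occur is, for large $n$, at most
\begin{equation}
\binom{n}{\lceil\delta n\rceil}\binom{n}{\lceil\zeta\delta n\rceil}
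e^{-\gamma w\zeta\delta n}
\leq(3e\ell/\zeta)^{2\delta n+2}\,e^{-\gamma w\zeta\delta n}
\leq e^{-\delta n}\leq 2^{-m}.
\label{eq.union}
\end{equation}

{\em Choice of scopes.} Take random scopes as in \S\,\ref{ssec.scopes}. For a
cell $(v,a)$, $a\in[q]^{w}$, put
$$
P(v,a)=\bigcup_{t\in[w]}E(i_{v,t},a_{t}),\qquad
O_{v}=\bigcup_{a\in[q]^{w}}P(v,a).
$$
Call $v$ {\em regular\/} if the $w$ sets $\bigcup_{b\in[q]}E(i_{v,t},b)$ are
pairwise disjoint, $v\notin O_{v}$, and $O_{u}\cap O_{v}=\emptyset$ for all
$u\in O_{v}$. By (C1), for a uniform index $i$ the set $\bigcup_{b}E(i,b)$
meets a given set of bounded size with probability $O(n^{-1}\log n)$. Expose
the scope of $v$ entry by entry, and then the scopes of the boundedly many
$u\in O_{v}$. This shows that $v$ fails to be regular with probability
$O(n^{-1}\log n)$. So, with probability $1-o(1)$, all but $\sqrt{n}$ nodes are
regular.

Call a cell $(v,a)$ {\em $\Lambda$-free\/} if $P(v,a)\cap\Lambda=\emptyset$.
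The node $v$ has $\prod_{t}|L_{i_{v,t}}(\Lambda)|$ such cells. Call it {\em
$\Lambda$-rich\/} if this number exceeds $q^{2\tau w}$. In the first
alternative of (C2), this has probability at most $(1-\zeta)^{w}$. In the
second, the $w$ independent variables
$\log\max\{1,|L_{i_{v,t}}(\Lambda)|\}/\log q$ lie in $[0,1]$ and have mean at
most $\tau$, so the probability is at most $e^{-2\tau^{2}w}$ by Hoeffding's
inequality \cite{Hoe63}. By (\ref{eq.union}), with probability $1-o(1)$, there
are fewer than $\zeta\delta n$ rich nodes for every $\Lambda$ of cardinality
$\lceil\delta n\rceil$. Fix scopes which have these two properties and the one
in Corollary \ref{cor.scopes}, with $\Delta=3\ell$.

{\em A face of the polytope.} Let $H$ be the undirected graph joining each $v$
to the nodes in $O_{v}\setminus\{v\}$. Consider the equations
\begin{equation}
\cc(\{u,v\})=0 \mbox{ for non-edges $\{u,v\}$ of } H,\qquad
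\cc(S)=0 \mbox{ for } |S|>w\ell+1.
\label{eq.face}
\end{equation}
They define a face of $\PC_{n,k}$. It is spanned by the imsets of {\em
admissible\/} graphs: the acyclic ones whose arrows run along edges of $H$ and
whose nodes have at most $w\ell$ parents. Define a linear mapping
$\cc\mapsto z\in\mathbb{R}^{\Omega}$ by $z(v,a)=\cc(\{v\}\cup P(v,a))$ for
regular $v$, and $z(v,a)=0$ otherwise.

If $v$ is regular, the sets $P(v,a)$ are distinct, have exactly $w\ell\geq 2$
elements, and contain no edge of $H$. Hence, for admissible $G$, only $v$ can
be the node in (\ref{eq.char}), and the image $z$ of $\cc_{G}$ satisfies
\begin{equation}
z(v,a)=1 ~~\Leftrightarrow~~ v \mbox{ is regular and } \pa_{G}(v)=P(v,a).
\label{eq.read}
\end{equation}
In particular, at most one cell of each node has the value $1$.

Take a $\rho$-approximation of $\PC_{n,k}$ with a lift of size $r$. Intersect
it with the subspace (\ref{eq.face}) and let $\PQ\subseteq\mathbb{R}^{\Omega}$
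be the image of the intersection. Then $\PQ$ has a lift of size $r$, and each
of its points is $\rho$ times a convex combination of images of admissible
graphs. We check the assumptions of Corollary \ref{cor.scopes} for
$s=\rho(1+4\zeta)\delta n$.

{\em Condition (a).} Let $V_{x}$ be the set of regular nodes outside $E(x)$.
Give each $v\in V_{x}$ the parent set $P(\pi_{v}(x))\subseteq E(x)$, and give
no parents to the other nodes. This graph is admissible and, by
(\ref{eq.read}), its image is $z_{x}$. Thus $z_{x}\in\PQ$. By (C3),
$\E_{x}|V_{x}|\geq\alpha n-o(n)\geq s+1$ for large $n$.

{\em Condition (b$'$).} A node which is not $\Lambda$-rich has a
$\Lambda$-free cell in $U$ with probability at most
$\theta q^{2\tau w}=q^{-\tau w}\leq e^{-\gamma w}$, independently of the other
nodes. By (\ref{eq.union}), with probability at least $1-2^{-m}$, there are
fewer than $\zeta\delta n$ such nodes for every $\Lambda$ of cardinality
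$\lceil\delta n\rceil$. Suppose that $U$ has this property, and let
$|W|\leq 5m/(\varepsilon w)\leq\zeta\delta n$.

Let $G$ be admissible, with image $z$. Let $\Lambda$ consist of the last
$\lceil\delta n\rceil$ nodes in an ordering consistent with its arrows. If
$v\notin\Lambda$ and $z(v,a)=1$, then $(v,a)$ is $\Lambda$-free. Counting the
nodes in $\Lambda$, the rich nodes, the remaining nodes and the cells in $W$,
we get
$$
z(U\cup W)\leq\lceil\delta n\rceil+3\zeta\delta n\leq(1+4\zeta)\,\delta n.
$$
Hence $\PQ(U\cup W)\leq s$, and Corollary \ref{cor.scopes} gives the bound on
$r$.
\end{proof}

\section{Size of approximations}

\subsection{Optimality of dynamic programming}

The first code uses balanced subsets of disjoint blocks and stores almost one
bit per node.

\begin{theorem}\label{thm.two}
For every $\varepsilon>0$ there are $k_{0}$ and $\rho>1$ such that, for every
$k\geq k_{0}$ and all large $n$,
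$$
2^{(1-\varepsilon)n}\leq\size(n,k,\rho)\leq\size(n,k,1)\leq n^{k+2}\,2^{n}.
$$
\end{theorem}

\begin{proof}
The upper bound is Lemma \ref{lem.dp}. It is enough to prove the lower bound
with $6\varepsilon$ in place of $\varepsilon$, for $\varepsilon<1/6$. Let
${\rm h}$ be the binary entropy function. Choose $0<\zeta\leq 1/8$ with
$2\,{\rm h}(3\zeta)\leq\tau$, and put $\alpha=1/2$ and $\delta=1/2-2\zeta$.
Choose $\ell\geq 2$ so large that $q=\binom{2\ell}{\ell}$ satisfies
$\log q>2\ell(1-\varepsilon)$. Take $m=\lfloor n/(2\ell)\rfloor$ disjoint
blocks of $2\ell$ nodes, and let $E(i,a)$ run over the $\ell$-element subsets
of the $i$-th block. The bounds on $m$, (C1) and (C3) clearly hold for large
$n$.

To verify (C2), let $n_{i}$ be the number of nodes of the $i$-th block outside
$\Lambda$, and put $y_{i}=\max\{0,n_{i}-\ell\}/(2\ell)$. Suppose that fewer
than $\zeta m$ lists are empty, that is, $n_{i}<\ell$ for fewer than $\zeta m$
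blocks. Since $\sum_{i}(n_{i}-\ell)\leq 2\zeta n+\ell$, for large $n$ we have
$$
\sum_{i}y_{i}\leq\frac{2\zeta n+\ell+\zeta m\ell}{2\ell}\leq 3\zeta m.
$$
Further, $|L_{i}(\Lambda)|=\binom{n_{i}}{\ell}\leq\binom{2\ell}{2\ell y_{i}}
\leq 2^{2\ell\,{\rm h}(y_{i})}$. As ${\rm h}$ is concave and increasing on
$[0,1/2]$, the sum in (C2) is at most
$2\ell m\,{\rm h}(3\zeta)\leq\tau m\ell\leq\tau m\log q$.

Proposition \ref{prop.code} applies with $\rho=1+16\zeta^{2}$, because
$\alpha/((1+4\zeta)\delta)=1/(1-16\zeta^{2})$. Finally,
$(1-5\varepsilon)m\log q\geq(1-6\varepsilon)n$ for large $n$.
\end{proof}

\subsection{Trade-off between size and accuracy}

A large factor $\rho$ requires a small $\delta$. Disjoint blocks are then of
no use, since $\Lambda$ may miss most of them. We take overlapping random sets
instead, as in a Bloom filter \cite{Blo70}.

\begin{theorem}\label{thm.trade}
There is an absolute constant $C$ such that, for every $\rho\geq 1$, every
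$k\geq C\rho\log^{2}(2\rho)$ and all large $n$,
$$
2^{n/(2\rho)}\leq\size(n,k,\rho)\leq n^{k+2}\,2^{\lceil n/\rho\rceil}.
$$
\end{theorem}

\begin{proof}
Again, the upper bound is Lemma \ref{lem.dp}. Put $\varepsilon=\zeta=1/500$,
$\alpha=1/e$ and $\delta=0.99/(e\rho)$, so that
$\rho<\alpha/((1+4\zeta)\delta)$. Put
$$
b=\lceil 200\ln(e/\delta)\rceil,\quad
q=\lceil(1+b)^{1/\tau}\rceil,\quad
\ell=\Big\lceil\frac{\ln q}{0.99\,\delta}\Big\rceil,\quad
m=\lfloor n/\ell\rfloor.
$$
Then $\ln q\geq 100$, and $n/(3\ell)\leq m\leq\delta n$ for large $n$. Let the
sets $E(i,a)$ be independent uniform $\ell$-element subsets of $N$.

Two sets with the same $i$ coincide, for some $i$, with probability at most
$mq^{2}/\binom{n}{\ell}=o(1)$. The number of sets containing a given node is
binomial with mean at most $q$, so it exceeds $\log n$ with probability at
most $(eq/\log n)^{\log n}=o(1/n)$. Thus (C1) holds with probability $1-o(1)$.

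A set $E(i,a)$ misses a given $\Lambda$ of cardinality $\lceil\delta n\rceil$
with probability at most $e^{-\delta\ell}$. Since
$\binom{mq}{bm}\leq q^{bm}\leq e^{0.99\,\delta\ell bm}$, the probability that
some such $\Lambda$ is missed by $bm$ of the sets is at most
$$
(e/\delta)^{\delta n+1}\,e^{-0.01\,\delta\ell bm}=o(1).
$$
Outside this event, the lists have average length at most $b$. By concavity,
the sum in (C2) is then at most $m\log(1+b)\leq\tau m\log q$.

The left side of (C3) lies in $[0,n]$, and its expectation over the choice of
the sets is $n(1-\ell/n)^{m}=n/e-o(n)$. This remains true after conditioning
on (C1) and (C2). Hence a code exists.

As $\varepsilon$, $\zeta$ and $\tau$ are absolute constants, $\ell$ is at most
an absolute constant times $\rho\log(2\rho)$. So
$C_{2}\,\ell\log\ell\leq C\rho\log^{2}(2\rho)$ for a suitable $C$. Further,
$\ell\leq(1+\ln q)/(0.99\,\delta)$ gives $(\ln q)/\ell\geq 0.99^{2}\delta$. By
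Proposition \ref{prop.code},
$$
\log\size(n,k,\rho)\geq 0.99\,m\log q\geq
\frac{0.99^{4}}{e\ln 2}\cdot\frac{n}{\rho}-O(1),
$$
and $0.99^{4}/(e\ln 2)>0.509$.
\end{proof}

Taking $\rho$ as large as the theorem permits, we find that the factor $k+1$
in Lemma \ref{lem.elem} is nearly the best possible.

\begin{corollary}
There is an absolute constant $c>0$ such that, for every sufficiently large
fixed $k$, approximating $\PC_{n,k}$ within the factor $ck/\log^{2}k$ requires
lifts of size at least $2^{n/k}$ for all large $n$.
\end{corollary}

\subsection{The case of two parents}

For $k=1$, the polytope $\PC_{n,k}$ is the forest polytope of the complete
graph, which has a linear lift of polynomial size \cite{Mar91}. One more
parent makes the size exponential.

\begin{theorem}\label{thm.k2}
There is an absolute constant $c>0$ such that $\size(n,k,1)\geq 2^{cn}$ for
every $k\geq 2$ and all large $n$.
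\end{theorem}

\begin{proof}
Since $\PC_{n,2}$ is a face of $\PC_{n,k}$, assume $k=2$. Let $\PK$ be the
polytope from Corollary \ref{cor.csp} for $\varepsilon=1/10$ and $m$ binary
variables. Its lifts have size at least $2^{m/2}$. We show that $\PK$ is a
linear image of a face of $\PC_{n,2}$ for some $n=O(m)$. This suffices, as
further nodes can be kept isolated.

Form an undirected graph $F$ whose vertices are the cells $(v,a)$ and the
pairs $(i,b)\in[m]\times[2]$. Make the cells of each $v$ a clique and the two
pairs of each $i$ a clique. Join $(v,a)$ to $(i_{v,t},b)$ whenever
$b\neq a_{t}$. The graph $F$ has $O(m)$ vertices and edges. Its stable sets
which meet all the listed cliques correspond to the elements $x\in[2]^{m}$.
They span a face of the stable set polytope of $F$, and this face projects
onto $\PK$.

For a vertex $f$ of $F$ with neighbours $g_{1},\ldots,g_{j}$, introduce nodes
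$f^{0},\ldots,f^{j}$, $f^{-}$ and $f^{+}$. Draw {\em compulsory\/} arrows
$f^{t-1}\to f^{t}\leftarrow g_{t}^{+}$ for $t\in[j]$, and {\em optional\/}
arrows $f^{j}\to f^{+}\leftarrow f^{-}$. In none of these triples are the two
outer nodes joined. Consider the face of $\PC_{n,2}$ on which $\cc$ vanishes
for all pairs not joined by an arrow and equals $1$ for all compulsory
triples. By (\ref{eq.char}), every graph on this face contains the compulsory
arrows. Moreover, $y_{f}\equiv\cc(\{f^{j},f^{+},f^{-}\})$ equals $1$ exactly
if the graph contains both optional arrows of $f$.

If $y_{f}=y_{g}=1$ for adjacent vertices $f$ and $g$, there is a directed
cycle through $f^{+}$ and $g^{+}$. Conversely, take the compulsory arrows and
the optional arrows of the vertices in a stable set. A directed cycle would
have to enter some $g^{+}$, continue into the chain of a neighbour $f$, and
leave it through $f^{+}$. This needs the optional arrows of both $f$ and $g$,
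so there is no cycle. Thus $\cc\mapsto y$ maps the face onto the stable set
polytope of $F$.
\end{proof}

\section*{Conclusions}

Theorems \ref{thm.two} and \ref{thm.trade} describe what convex formulations
of BN structure learning can achieve. As the number of parents grows, dynamic
programming gives an exact formulation with the optimal exponent. Its partial
version gives approximations whose exponent is optimal within a factor of two.
Neither auxiliary variables nor semidefinite constraints change this. The
bounds concern formulations fixed before the data are seen and valid for all
linear objectives. They do not bound the running time of methods which
generate their constraints from the objective at hand.

Two quantitative questions remain. One is the exact exponent for a given
$\rho>1$ and large $k$. The other is the exact base for a fixed $k$. We do not
know whether $\size(n,k,1)=2^{n-o(n)}$ already for some constant $k$.

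\end{document}
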